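\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{note}[theorem]{Note}

\newcommand{\R}{\mathbf{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathcal{F}}
\renewcommand{\H}{\mathcal{H}}
\renewcommand{\S}{\mathbf{S}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\tilde}{\widetilde}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Total curvature and rigidity in dimension five]
{Total curvature and rigidity of hypersurfaces\\ in Cartan-Hadamard $5$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the total absolute curvature of a closed hypersurface immersed in a Cartan-Hadamard manifold of dimension $n\leq 5$ is at least the volume of the unit sphere, and that equality forces the hypersurface to bound a flat convex body. This answers questions of Willmore-Saleemi and Gromov up to dimension five. The inequality also holds in every codimension. The proof integrates the Chern-Gauss-Bonnet form over the subdifferential of a convex function, which satisfies a Monge-Amp\`ere type equation together with a balancing condition along its creases.
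\end{abstract}

\maketitle

\section{Introduction}

A \emph{Cartan-Hadamard manifold} is a complete simply connected Riemannian manifold $M^n$, $n\geq2$, with sectional curvature $K\leq 0$. A set $X\subset M$ is \emph{convex} when the geodesic between any two of its points stays in $X$, and is \emph{flat} when $K\equiv 0$ on $X$. By a \emph{convex body} we mean a compact convex set with interior points. All submanifolds are smooth, and \emph{closed} means compact, connected, and without boundary. The \emph{total absolute curvature} of a closed hypersurface $\Gamma$ immersed in $M$ is
$$
\tilde\G(\Gamma):=\int_\Gamma|GK|,
$$
where the Gauss-Kronecker curvature $GK$ is the product of the principal curvatures. Chern-Lashof \cite{CL} proved that in $\R^n$ this quantity is at least the volume $|\S^{n-1}|$ of the unit sphere, with equality only for convex hypersurfaces. Whether their theorem survives in Cartan-Hadamard manifolds is a problem which goes back to Willmore-Saleemi \cite{WS} and Gromov \cite[p.~66]{BGS}. We solve it up to dimension five.

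\begin{theorem}\label{thm:main}
Let $\Gamma$ be a closed hypersurface immersed in a Cartan-Hadamard manifold $M^n$, $n\leq 5$. Then
\begin{equation}\label{eq:main}
\tilde\G(\Gamma)\geq|\S^{n-1}|,
\end{equation}
with equality only if $\Gamma$ is embedded and bounds a flat convex body.
\end{theorem}

For $n\leq 3$, inequality \eqref{eq:main} follows from the Gauss-Bonnet theorem and a convex hull argument of Kleiner \cite{Kl}. The equality case for $n=3$ was treated by Schroeder-Strake \cite{SS} for strictly convex surfaces, by Ghomi \cite{Gh1} for simply connected surfaces, and by Ghomi-Hoisington-Raffaelli-Stavroulakis \cite{GHRS} in general. For $n\geq4$ the existing literature obtains \eqref{eq:main}, even for convex $\Gamma$, only under further hypotheses. These include constant curvature near $\Gamma$ \cite{GSt}, nullity at least $n-3$ \cite{Gh2}, and pinched negative curvature \cite{Gh3}. In particular, \cite{Gh3} covers convex hypersurfaces in dimension five when $-1\leq K\leq-(1+\sqrt{113})/14$. Much of the interest in \eqref{eq:main} arose because it implies the Euclidean isoperimetric inequality \cite{Kl,GSp}. That consequence has recently been obtained by other means, in dimension five by Chen-Ghomi-Wang \cite{CGW} and then in all dimensions \cite{OAI}. We do not use those results.

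Theorem \ref{thm:main} comes from a statement which is valid in any codimension. Let $\Gamma$ be a closed submanifold immersed in $M$, with $0<\dim\Gamma<n$. Let $U\Gamma$ be its unit normal bundle, and $A_\nu(v):=(\nabla_v\nu)^\top$ be its shape operator with respect to a normal $\nu$. The \emph{total positive curvature} of $\Gamma$ is
$$
\G_+(\Gamma):=\int_{\{\nu\in U\Gamma\,:\,A_\nu>0\}}\det A_\nu .
$$
The \emph{convex hull} of a set is the smallest closed convex set containing it.

\begin{theorem}\label{thm:main2}
Let $\Gamma$ be a closed submanifold immersed in a Cartan-Hadamard manifold $M^n$, $n\leq5$. Then $\G_+(\Gamma)\geq|\S^{n-1}|$. If equality holds, and the convex hull of $\Gamma$ has interior points, then the convex hull is flat.
\end{theorem}

This yields the Chern-Lashof inequality in its original generality.

\begin{corollary}
Every closed submanifold $\Gamma$ immersed in a Cartan-Hadamard manifold $M^n$, $n\leq5$, satisfies $\int_{U\Gamma}|\det A_\nu|\geq2|\S^{n-1}|$.
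\end{corollary}
\begin{proof}
Since $A_{-\nu}=-A_\nu$, the normals with $A_\nu>0$ and those with $A_\nu<0$ each contribute $\G_+(\Gamma)$ to the integral.
\end{proof}

The Chern-Gauss-Bonnet theorem, which is also the starting point of \cite{Gh2,Gh3}, expresses $|\S^{n-1}|$ as a sum of three terms when $n=4$ or $5$. The first is the total curvature. The second is linear in the ambient curvature and has the favorable sign. The third involves the Pfaffian and has the wrong sign. Our approach is to change the cycle over which the Chern-Gauss-Bonnet form is integrated. In Section \ref{sec:measures} we replace the normal bundle of $\Gamma$ by the subdifferential of a convex function $f$ on the convex hull of $\Gamma$. In Section \ref{sec:balanced} we use Brouwer's theorem to choose $f$ so that, away from $\Gamma$, the first term is essentially three times the third. An algebraic inequality then suggests that the second term should absorb both. The main difficulty, which first appears in dimension five, is that the Pfaffian term concentrates on \emph{creases} of $f$, where the subdifferential is a segment. We therefore also arrange that the first and third terms have the same center of mass on each such segment. Section \ref{sec:creases} shows that this suffices, and the theorems follow in Section \ref{sec:proofs}. Dimensions $n\geq6$ are not settled here; see Note \ref{note:higher}.

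\section{Curvature Measures of Convex Functions}\label{sec:measures}

Here we attach some measures to a convex function and relate them by the Chern-Gauss-Bonnet theorem. They are Riemannian versions of the Hessian measures studied in \cite{Fu,CH}. From now on $M$ is an oriented Cartan-Hadamard manifold with $2\leq n\leq5$, and $\Omega\subset M$ is a compact convex set of diameter $\Delta$. We write $|xy|$ for distance, $\log_x:=\exp_x^{-1}$, and $\pi\colon TM\to M$ for the projection. Points of $TM$ are denoted by $(x,\theta)$, and
$$
t=t(\theta):=\frac{1-|\theta|^2}{2}.
$$
The tangent space of $TM$ at $(x,\theta)$ is identified with $T_xM\oplus T_xM$ by its horizontal and vertical parts, which gives $TM$ the Sasaki metric. Hausdorff measure is denoted by $\H^k$.

Let $\F$ be the set of lower semicontinuous convex functions $f\colon M\to[-2\Delta-1,0]\cup\{\infty\}$ such that $\dom f:=\{f<\infty\}$ is a nonempty subset of $\Omega$. Each $f\in\F$ is determined by the compact convex set
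$$
C_f:=\{(x,h):f(x)\leq h\leq0\}\subset M\times\R .
$$
The Hausdorff distance between these sets makes $\F$ a compact metric space. The \emph{subdifferential} $\partial f(x)$, for $x\in\dom f$, is the convex set of all $\theta\in T_xM$ with
\begin{equation}\label{eq:sub}
f(y)\geq f(x)+\langle\theta,\log_xy\rangle\qquad\text{for all }y\in M .
\end{equation}
Let $\Lambda=\Lambda_f\subset TM$ be the set of these pairs $(x,\theta)$. For $(x,\theta)$, $(x',\theta')\in\Lambda$, \eqref{eq:sub} gives
\begin{gather}
f(x)\leq\min f+\Delta|\theta|,\label{eq:min}\\
\langle\theta,\log_xx'\rangle+\langle\theta',\log_{x'}x\rangle\leq0.\label{eq:mono}
\end{gather}

We parametrize $\Lambda$ by the resolvent of $f$, as in \cite{Jo}. For $z\in M$ let $J_f(z)$ be the unique minimum point of $x\mapsto f(x)+|xz|^2/2$. By convexity, $(x,\theta)\in\Lambda$ if and only if $x=J_f(\exp_x\theta)$. So
$$
\Xi_f(z):=\big(J_f(z),\log_{J_f(z)}z\big)
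$$
is a bijection $M\to\Lambda$ whose inverse is $\exp$. By \eqref{eq:mono}, the distance between $\exp_x(s\theta)$ and $\exp_{x'}(s\theta')$, which is convex in $s$, is nondecreasing for $s\geq0$. Hence $J_f$ is $1$-Lipschitz, and $\Xi_f$ is locally Lipschitz, uniformly in $f$. Furthermore, $(J_f(z),f(J_f(z)))$ is the unique minimum point of $h+|xz|^2/2$ on $C_f$. Therefore $\Xi_f(z)$ and $f(J_f(z))$ are continuous in $(f,z)$.

Let $e_i$ be a local positive orthonormal frame on $M$. Let $D\theta^i$ be the $1$-forms on $TM$ which give the components of the vertical part of a vector. Let $Q^{ik}$ be the pullbacks to $TM$ of the negatives of the curvature $2$-forms, so that $Q^{ik}(e_i,e_k)=-K(e_i,e_k)$. Define $n$-forms on $TM$ by
$$
\Phi_j:=\frac{1}{2^jj!(n-2j)!}\sum_{s\in S_n}\operatorname{sgn}(s)\,
Q^{s_1s_2}\wedge\dots\wedge Q^{s_{2j-1}s_{2j}}\wedge D\theta^{s_{2j+1}}\wedge\dots\wedge D\theta^{s_n},
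$$
with $\Phi_j:=0$ for $2j>n$. They do not depend on the frame. Also let $\Phi_*$ be the pullback of the volume form of $M$. For $j=0,1,2,*$ we define measures $\mu_j=\mu_j^f$ on $\Lambda$ by
$$
\int\zeta\,d\mu_j:=\int_M\Xi_f^*(\zeta\,\Phi_j).
$$

\begin{proposition}\label{prop:measures}
The measures $\mu_j$ have the following properties.
\begin{enumerate}
\item[(i)] They are nonnegative, and $\mu_j(\{|\theta|\leq1\})$ is bounded by a constant which depends only on $M$ and $\Omega$.
\item[(ii)] If $\zeta$ is a continuous function on $TM\times\R$ which vanishes for $|\theta|\geq1$, then $\int\zeta(x,\theta,f(x))\,d\mu^f_j$ is continuous in $f\in\F$.
\item[(iii)] Let $w_2$ be a smooth function of $t$ which vanishes for $t\leq0$, and set $w_1:=w_2'$, $w_0:=w_2''$. Then
\begin{equation}\label{eq:CGB}
\int w_0\,d\mu_0-\int w_1\,d\mu_1+\int w_2\,d\mu_2=\int_{\R^n}w_0(t(\theta))\,d\theta .
\end{equation}
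\end{enumerate}
\end{proposition}

The proof needs two lemmas. We say $(x,\theta)=\Xi_f(z)$ is \emph{regular} if $\Xi_f$ is differentiable at $z$, which holds almost everywhere. The image $P$ of $d\Xi_f$ at $z$ is then an $n$-dimensional subspace of $T_xM\oplus T_xM$. A quadratic form $S$ on $T_xM$ is a \emph{lower form} at a point $(x,\theta)\in\Lambda$ if
$$
f(\exp_xy)\geq f(x)+\langle\theta,y\rangle+\tfrac12S(y)+o(|y|^2).
$$
Note that $0$ is always a lower form. Also, a convex combination of lower forms at $(x,\theta_0)$ and $(x,\theta_1)$ is a lower form at the corresponding combination of $\theta_0$ and $\theta_1$. The next lemma adapts Rockafellar's theory of generalized second derivatives \cite{Ro} to our setting.

\begin{lemma}\label{lem:regular}
At a regular point there are a positive orthonormal basis $e_i$ of $T_xM$, and numbers $a_i,b_i\geq0$ with $a_i^2+b_i^2=1$, such that the vectors $(a_ie_i,b_ie_i)$ form a positive basis of $P$. Every lower form $S$ satisfies $S(v)\leq\langle v,v'\rangle$ for all $(v,v')\in P$. Furthermore, for every $L>0$,
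$$
S_L(y):=\sum_{a_i>0}\frac{b_i}{a_i}\,y_i^2+L\sum_{a_i=0}y_i^2
$$
is a lower form.
\end{lemma}
\begin{proof}
Use normal coordinates centered at $x$, and regard elements of $\partial f$ as covectors. At $(x,\theta)$ the coordinate splitting agrees with the horizontal and vertical one. For small $\xi\in T_zM$ write $\Xi_f(\exp_z\xi)=(x_\xi,\theta+\theta_\xi)$. Then $x_\xi=V\xi+o(|\xi|)$ and $\theta_\xi=W\xi+o(|\xi|)$ for linear maps $V$, $W$, and $P$ is the image of $(V,W)$. Set $g(y):=f(y)-f(0)-\theta\cdot y\geq0$. Since the Christoffel symbols vanish at the origin, \eqref{eq:sub} gives
\begin{equation}\label{eq:cubic}
g(y)\geq g(x_\xi)+\theta_\xi\cdot(y-x_\xi)-O(|y|^3+|\xi|^3).
\end{equation}
Divide the segment from $\xi_1$ to $\xi_2$ into $m$ equal parts, apply \eqref{eq:cubic} in both directions to consecutive points, and sum. As $m$ is arbitrary, we obtain
$$
g(x_{\xi_2})-g(x_{\xi_1})=\tfrac12W(\xi_1+\xi_2)\cdot V(\xi_2-\xi_1)+o(|\xi_1|^2+|\xi_2|^2).
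$$
In particular $g(x_\xi)=\frac12W\xi\cdot V\xi+o(|\xi|^2)$, which proves the upper bound for lower forms. Comparing the last two formulas shows that $W\xi_1\cdot V\xi_2$ is symmetric, and it is positive semidefinite since $g\geq0$. So $P$ is a Lagrangian subspace on which $\langle v,v'\rangle\geq0$, and the spectral theorem gives the basis $(a_ie_i,b_ie_i)$.

The differential of $\exp$ sends this basis to $Y_i(1)$, where $Y_i$ are the Jacobi fields along $s\mapsto\exp_x(s\theta)$ with $Y_i(0)=a_ie_i$ and $Y_i'(0)=b_ie_i$. For any nontrivial linear combination $Y$ of them, $|Y|^2$ is convex with nonnegative derivative at $0$. So the $Y_i(s)$ are independent for all $s>0$. They are positively oriented for small $s$, and hence for $s=1$.

Finally, choose $\xi$ linearly in $y$ so that $V\xi=\sum_{a_i>0}y_ie_i$ and $W\xi=\sum_{a_i>0}(b_i/a_i)y_ie_i+(L/2)\sum_{a_i=0}y_ie_i$. Then \eqref{eq:cubic} yields $g(y)\geq W\xi\cdot y-\frac12W\xi\cdot V\xi+o(|y|^2)=\frac12S_L(y)+o(|y|^2)$.
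\end{proof}

For an algebraic curvature tensor $Q$ on $\R^4$, with curvature forms $Q^{ik}$, set
$$
\Pf(Q):=\big(Q^{12}\wedge Q^{34}-Q^{13}\wedge Q^{24}+Q^{14}\wedge Q^{23}\big)(e_1,\dots,e_4),
\qquad q:=\sum_{i<k}Q^{ik}(e_i,e_k).
$$
The lower bound below is the theorem of Milnor and Chern \cite{Ch}. The upper bound follows the computation in \cite[Sec.~2]{Gh3}, but uses no pinching.

\begin{lemma}\label{lem:Pf}
If the sectional curvatures of $Q$ are nonnegative, then $0\leq\Pf(Q)\leq\frac5{12}q^2$.
\end{lemma}
\begin{proof}
Regard $Q$ as an operator on $2$-forms. With respect to the self-dual and anti-self-dual forms, let $Q_\pm$ be its diagonal blocks and $Z$ its off-diagonal block. Then $2\Pf(Q)=|Q_+|^2+|Q_-|^2-2|Z|^2$, and $\tr Q_\pm=q/2$ by the Bianchi identity. If $\omega_\pm$ are unit forms in the two summands, then $\omega_+\pm\omega_-$ are decomposable. So $\langle Q_+\omega_+,\omega_+\rangle+\langle Q_-\omega_-,\omega_-\rangle\geq0$. Let $\kappa$ be the least eigenvalue of $Q_+$. Then $Q_\pm\mp\kappa I$ are positive semidefinite with traces $q/2\mp3\kappa$, and in particular $|\kappa|\leq q/6$. The norm of such an operator is at most its trace. Thus
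$$
|Q_\pm|^2\leq(q/2\mp3\kappa)^2\pm\kappa q-3\kappa^2 ,
$$
and so $2\Pf(Q)\leq q^2/2+12\kappa^2\leq5q^2/6$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:measures}]
By the area formula, $\mu_j=\sigma_j\H^n$ on $\Lambda$, where $\sigma_j$ is the value of $\Phi_j$ on the basis of Lemma \ref{lem:regular}. Thus $\sigma_0=b_1\cdots b_n$, $\sigma_*=a_1\cdots a_n$, and for $j=1,2$,
\begin{equation}\label{eq:sigma}
\sigma_j=\sum_{|I|=2j}P_I\prod_{i\in I}a_i\prod_{i\notin I}b_i .
\end{equation}
Here $P_{\{i,k\}}:=-K(e_i,e_k)$, and for $|I|=4$, $P_I$ is the Pfaffian of the restriction of $Q$ to the span of $e_i$, $i\in I$. So $\sigma_j\geq0$ by Lemma \ref{lem:Pf}. If $|\theta|\leq1$, then $z=\exp_x\theta$ lies within distance $1$ of $\Omega$, where $\Xi_f$ is uniformly Lipschitz. This proves (i). Property (ii) follows since the Jacobian minors of uniformly convergent, uniformly Lipschitz maps converge weak-$*$ \cite[Thm.~8.20]{Da}.

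To prove (iii), recall that the Thom form of Mathai-Quillen \cite{MQ}, \cite[Sec.~1.6]{BGV}, which is a constant multiple of $e^{t/\tau}\sum_j(-\tau)^j\Phi_j$, is closed for every $\tau>0$. Equivalently, $dt\wedge\Phi_0=0$ and $d\Phi_j=dt\wedge\Phi_{j+1}$. Since $\Phi_3=0$, it follows that $w_0\Phi_0-w_1\Phi_1+w_2\Phi_2$ is closed. Fix $o\in\Omega$, and move $J_f(z)$ to $o$ along the geodesic $x_s(z)$, $0\leq s\leq1$. Then $(x_s(z),\log_{x_s(z)}z)$ is a locally Lipschitz homotopy from $\Xi_f$ to $\log_o\colon M\to T_oM$. The pullback of our form has compact support, because $x_s(z)\in\Omega$. Stokes' theorem now gives \eqref{eq:CGB}.
\end{proof}

We record two consequences of Lemma \ref{lem:Pf}:
\begin{equation}\label{eq:algebra}
\sigma_0\sigma_2\leq\tfrac54\sigma_1^2,\qquad\text{and}\qquad
\sigma_0\sigma_2\leq\tfrac5{12}\sigma_1^2\quad\text{if $n=5$ and $a_5=0$}.
\end{equation}
To see these we may assume that all $b_i>0$. Let $Q'$ be the pullback of $Q$ by the map $e_i\mapsto\sqrt{a_i/b_i}\,e_i$. Its sectional curvatures are nonnegative. By \eqref{eq:sigma}, $\sigma_1/\sigma_0=\sum_{i<k}Q'^{ik}(e_i,e_k)$, and $\sigma_2/\sigma_0$ is the sum of the Pfaffians of $Q'$ on the coordinate $4$-planes. Each coordinate $2$-plane lies in at most three of these, and only one of them contributes when $a_5=0$. So \eqref{eq:algebra} follows.

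The last fact we need is a form of Kleiner's observation \cite{Kl} that convex hulls carry no curvature away from the generating set.

\begin{lemma}\label{lem:cut}
Let $(x,\theta)\in\Lambda$ be a regular point with $\sigma_0>0$. If $(x,f(x))$ lies in the convex hull of a compact set $X\subset C_f$, then $(x,f(x))\in X$.
\end{lemma}
\begin{proof}
All $b_i$ are positive, so $S_1$ is a positive definite lower form. Thus, for some $\kappa>0$, the function $\psi(y):=f(x)+\langle\theta,\log_xy\rangle+\kappa|xy|^2$ is convex on a small ball $U$ about $x$, and $f\geq\psi+\kappa|xy|^2$ there. For small $\delta>0$, replacing $f$ by $\max\{f,\psi+\delta\}$ on $U$ gives a lower semicontinuous convex function. This removes from the epigraph of $f$ a set which contains $(x,f(x))$ and shrinks to that point as $\delta\to0$. If $(x,f(x))\notin X$, we obtain a closed convex set which contains $X$ but not $(x,f(x))$, a contradiction.
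\end{proof}

\section{Balanced Functions}\label{sec:balanced}

Here we construct the function $f$. Fix a smooth function $\phi\geq0$ on $\R$ which is supported in $[0,1]$ and has integral $1$. For $0<\epsilon<1/4$ set
$$
w_0(t):=\frac1\epsilon\,\phi\Big(\frac t\epsilon\Big),\qquad w_1(t):=\int_0^tw_0,\qquad w_2(t):=\int_0^tw_1 .
$$
So $w_0=0$ and $w_1=1$ for $t\geq\epsilon$, and $w_2\leq t$ for $t\geq0$. Given $\eta>0$ and $\lambda\geq0$, we associate to $f\in\F$ the measures
$$
\alpha:=(w_0+\eta w_1)\,\mu_0,\qquad\qquad\beta:=3w_2\,\mu_2+\lambda\,(1-2|\theta|)_+\,\mu_* .
$$
Both are carried by $\{|\theta|\leq1\}$. The terms with $\eta$ and $\lambda$ are included for the sake of the equality case. We call $f$ \emph{balanced} if it has the following two properties, where $\pi_*$ is the pushforward to $M$:
\begin{enumerate}
\item[(B1)] $\pi_*\alpha\geq\pi_*\beta$, with equality on $\{f<0\}$.
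\item[(B2)] For every $y\in\dom f$, we have $\pi_*\big(\langle\theta,\log_xy\rangle(\alpha-\beta)\big)\geq0$ on $\{f<0\}$.
\end{enumerate}
In the interior of $\dom f$, and where $f<0$, these say that $\alpha$ and $\beta$ have the same mass and the same center of mass in each fiber $\partial f(x)$.

\begin{proposition}\label{prop:exist}
For all $\epsilon$, $\eta$, $\lambda$ as above, there exists a balanced function $f\in\F$ such that either $\dom f=\Omega$ or $\min f\leq-\Delta-1$.
\end{proposition}

Following Alexandrov's method for Monge-Amp\`ere equations \cite{Al}, we approximate $f$ by convex envelopes of finitely many points, whose heights are adjusted to obtain (B1). We also move the points horizontally, in the spirit of centroidal Voronoi tessellations \cite{DFG}, to obtain (B2). The second alternative in the proposition takes the place of an a priori bound, and will be excluded in Section \ref{sec:proofs}.

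\begin{proof}
We identify all tangent spaces of $M$ with $\R^n$ by a smooth orthonormal frame. Fix $o\in\Omega$, and let $\Omega_r:=\{x\in\Omega:|ox|\leq r\}$ for $0\leq r\leq\Delta$. Let $0<\delta<1/2$. Choose finitely many points $c_i\in\Omega$ and continuous functions $\chi_i\geq0$, supported within distance $\delta^2$ of $c_i$, with $\sum\chi_i=1$ on $\Omega$. Below $C$ denotes various constants which depend only on $M$, $\Omega$, and the frame.

\emph{Step 1: a fixed point.} Our unknowns are numbers $h_i\in[-2\Delta-1,1]$ and vectors $\xi_i\in\R^n$ with $|\xi_i|\leq\delta$. Set
$$
r:=\min\{\Delta,\;2\Delta+1+\min_ih_i\},
$$
and let $p_i$ be the point of $\Omega_r$ nearest to $\exp_{c_i}\xi_i$. Define $f\in\F$ by letting $C_f$ be the convex hull of $\Omega_r\times\{0\}$ and the points $(p_i,\min\{h_i,0\})$. Then $\dom f=\Omega_r$. Tubular neighborhoods of convex sets in $M\times\R$ are convex, so taking convex hulls does not increase Hausdorff distances. Hence $f$ depends continuously on the unknowns. On $M\times\R$ define
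$$
k_i:=\big(1-\delta^{-2}\operatorname{dist}(\,\cdot\,,(p_i,h_i))\big)_+,\qquad\rho_i:=\frac{k_i}{\max\{1,\sum_jk_j\}},
$$
and regard $\rho_i$ as a function on $\Lambda$ by evaluating it at $(x,f(x))$. Then $\sum\rho_i\leq1$, with equality when $(x,f(x))$ is one of the points $(p_i,h_i)$. So Lemma \ref{lem:cut} gives
\begin{equation}\label{eq:rho}
\textstyle\sum\rho_i=1\quad\text{at $\alpha$-almost every point with }f(x)<0 .
\end{equation}
Set
$$
\alpha_i:=\int\rho_i\,d\alpha,\qquad\beta_i:=\int\chi_i\,d\beta,\qquad m_i:=\int\rho_i\,\theta\,d\alpha-\int\chi_i\,\theta\,d\beta .
$$
These are continuous in the unknowns, by Proposition \ref{prop:measures}(ii). Send $(h_i,\xi_i)$ to the point of $[-2\Delta-1,1]\times\{|\xi|\leq\delta\}$ nearest to $(h_i+\alpha_i-\beta_i,\ \xi_i-m_i)$. By Brouwer's theorem this map has a fixed point, which we use from now on.

If $\alpha_i>\beta_i$, then $h_i=1$. But then $\rho_i=0$ on $\Lambda$, and so $\alpha_i=0$, which is absurd. Thus $\alpha_i\leq\beta_i$ for all $i$. If $\alpha_i<\beta_i$ for some $i$, then $h_i=-2\Delta-1$, and so $r=0$. In that case $\Lambda=T_oM$, where $\beta$ vanishes, so $\beta_i=0$, which is again absurd. We conclude that, for all $i$,
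\begin{equation}\label{eq:fixed}
\alpha_i=\beta_i,\qquad\text{and}\qquad m_i=0\ \text{ or }\ \xi_i=-\delta\,m_i/|m_i| .
\end{equation}

\emph{Step 2: the moments.} We claim that
\begin{equation}\label{eq:moment}
\langle m_i,\log_{c_i}y\rangle\geq-C\sqrt\delta\,\alpha_i\qquad\text{for all }y\in\Omega_r .
\end{equation}
We may assume that $m_i\neq0$, and so $\alpha_i=\beta_i>0$. Write $c,p,\xi,m$ for $c_i,p_i,\xi_i,m_i$, and set $v:=\log_cp$. Note that $|m|\leq2\alpha_i$. Since $\beta_i>0$, there is a point $x_0\in\Omega_r$ within distance $\delta^2$ of $c$. In particular $|v|\leq C\delta$.

Let $(x,\theta)$ and $(x',\theta')$ lie in the supports of $\chi_i\beta$ and $\rho_i\alpha$ respectively. Then $\log_xx'=v+O(\delta^2)$ and $\log_{x'}x=-v+O(\delta^2)$. So $\langle\theta'-\theta,v\rangle\geq-C\delta^2$ by \eqref{eq:mono}. Integrating over both measures, which have equal mass, we obtain
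\begin{equation}\label{eq:mv}
\langle m,v\rangle\geq-C\delta^2\alpha_i .
\end{equation}
Since $p$ is the point of $\Omega_r$ nearest to $\exp_c\xi$, we have $\langle\log_p\exp_c\xi,\log_py\rangle\leq0$ for all $y\in\Omega_r$. Here $\log_p\exp_c\xi=\xi-v+O(\delta^2)$. Furthermore $\log_px_0=-v+O(\delta^2)$, and $\log_py=\log_cy+O(\delta)$. Thus
$$
|v|^2\leq\langle\xi,v\rangle+C\delta^3,\qquad\text{and}\qquad\langle\xi,\log_cy\rangle\leq\Delta|v|+C\delta^2 .
$$
Multiply both inequalities by $|m|$, and use $|m|\xi=-\delta m$. The first one and \eqref{eq:mv} give $|m||v|^2\leq C\delta^3\alpha_i$, and hence $|m||v|\leq C\delta^{3/2}\alpha_i$. The second then gives \eqref{eq:moment}.

\emph{Step 3: the limit.} Denote the function just obtained by $f_\delta$. Along a sequence $\delta\to0$, $f_\delta$ converges to some $f\in\F$, and $r$ converges to some $r_0$. Then $\dom f=\Omega_{r_0}$. If $r_0<\Delta$, then $\min f_\delta<-\Delta-1$ for small $\delta$. So one of the stated alternatives holds.

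Let $\zeta\geq0$ be a continuous function on $M$ with compact support. Multiply $\alpha_i=\beta_i$ by $\zeta(c_i)$ and sum over $i$. Since $\sum\rho_i\leq1$, Proposition \ref{prop:measures} yields $\int\zeta\,d\alpha\geq\int\zeta\,d\beta$ for the limit function $f$. Next let $X_0$ be the compact set of points $x$ such that $f(x)=0$ and $\partial f(x)$ meets $\{|\theta|\leq1\}$. Suppose that the support of $\zeta$ misses $X_0$. By continuity of $\Xi_f$ and $f\circ J_f$ in $f$, for small $\delta$ we have $f_\delta(x)<0$ whenever $(x,\theta)\in\Lambda_{f_\delta}$, $|\theta|\leq1$, and $\zeta(x)>0$. So \eqref{eq:rho} applies, and we obtain $\int\zeta\,d\alpha=\int\zeta\,d\beta$. In the same way, applying \eqref{eq:moment} to points $y_\delta\in\dom f_\delta$ which converge to $y\in\dom f$ gives $\int\zeta\langle\theta,\log_xy\rangle\,d(\alpha-\beta)\geq0$. Since $\{f<0\}\subset M\setminus X_0$, $f$ is balanced.
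\end{proof}

\section{Estimates along Creases}\label{sec:creases}

Here we show that, for a balanced function, the middle term of \eqref{eq:CGB} dominates the other two, apart from the mass of $\mu_0$ over $\{f=0\}$.

\begin{proposition}\label{prop:estimate}
There is a constant $N\geq1$, depending only on $\phi$, such that if $\eta=1/N$ and $\epsilon<1/(4N)$, then every balanced function $f$ satisfies
\begin{equation}\label{eq:estimate}
\int_{\{f<0\}}w_0\,d\mu_0+\int w_2\,d\mu_2\leq\frac{19}{20}\int w_1\,d\mu_1+4N\epsilon\,\mu_2(\{|\theta|\leq1\}).
\end{equation}
Furthermore, $\eta\,\mu_0\geq\lambda(1-2|\theta|)_+\,\mu_*$.
\end{proposition}

The constant $N$ comes from the following inequality for concave functions of one variable.

\begin{lemma}\label{lem:segment}
There is $N\geq1$ with the following property. Let $u\geq0$ be a concave function on an open interval $I\subset\R$. Evaluate $w_j$ at $t(s):=\tau-s^2/2$, where $\tau\leq1/2$, and suppose that $\sup_It\geq N\epsilon$. Let $A$ and $T$ be the masses of the measures
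$$
\mathsf a:=(w_0+w_1/N)\,u^4\,ds,\qquad\text{and}\qquad\mathsf t:=w_2\,ds
$$
on $I$, and set $G:=\int_Iw_1u^2\,ds$. Then $G^2\geq AT/5$. Suppose further that $A>0$, and that one of the following holds:
\begin{enumerate}
\item[(a)] $\mathsf a$ and $\mathsf t$ have the same center of mass;
\item[(b)] $I$ is unbounded below, and the center of mass of $\mathsf a$ exceeds that of $\mathsf t$.
\end{enumerate}
Then $G^2\geq5AT/2$.
\end{lemma}
\begin{proof}
Suppose there is a sequence of counterexamples with $N\to\infty$, and let $t_*:=\sup_It$. Map $I\cap\{t>0\}$ onto $(0,1)$ by an increasing affine map, divide $t$ and $\epsilon$ by $t_*$, and normalize $\sup_{(0,1)}u=1$. This does not affect $AT/G^2$, or conditions (a) and (b), provided that the coefficient $1/N$ is replaced by $t_*/N$. Now that coefficient and $\epsilon$ tend to $0$. Each $t$ is a concave quadratic polynomial on $[0,1]$ with $0\leq t\leq1$ and maximum $1$. After passing to a subsequence, $t$ converges to a polynomial of degree at most two with the same properties, $u$ converges locally uniformly on $(0,1)$ to a concave function, and $\mathsf a$ converges weakly. We keep the same letters for the limits, and extend $u$ continuously to $[0,1]$. Then
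$$
G=\int_0^1u^2\,ds\geq\tfrac13,\qquad\mathsf t=t\,ds,\qquad\mathsf a=A_0\delta_0+A_1\delta_1,
$$
where $\delta_k$ is the unit mass at $k=0,1$. Here $A_k=0$ unless $t(k)=0$, in which case
\begin{equation}\label{eq:ends}
A_k\leq u(k)^4/|t'(k)| .
\end{equation}
Indeed $\int w_0\,dt=1$, and by concavity the values of the approximating functions near $k$ cannot exceed $u(k)$ in the limit. Since we began with counterexamples, $A=A_0+A_1>0$. Concavity also gives $G\geq(u(0)^2+u(1)^2)/3$.

If $t$ vanishes only at one end point $k$, then $T\leq|t'(k)|/2$. So $AT\leq u(k)^4/2\leq9G^2/2$. If $t$ vanishes at both, then $t=4s(1-s)$, $|t'(k)|=4$, and $T=2/3$. So $AT\leq(u(0)^4+u(1)^4)/6\leq3G^2/2$. Thus $G^2\geq2AT/9>AT/5$ in the limit, which proves the first claim.

Next suppose that (a) holds along the sequence. The center of mass of $\mathsf t$ lies in $(0,1)$, so $A_0,A_1>0$. Hence $t=4s(1-s)$, and $A_0=A_1=A/2$. By \eqref{eq:ends}, $u^4\geq2A$ at both end points, and therefore on $[0,1]$. If (b) holds along the sequence, then $t(0)=0$, and $u$ is nonincreasing, since it comes from nonnegative concave functions on intervals unbounded below. Also $A_1>0$. So again $t=4s(1-s)$, and now $A_1\geq A/2$. Thus $u^4\geq u(1)^4\geq2A$ on $[0,1]$. In either case $G^2\geq2A=3AT>5AT/2$, which completes the proof.
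\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:estimate}]
We partition $\Lambda$ into Borel sets according to the dimension of $\partial f(x)$, and prove \eqref{eq:estimate} on each part. Conditions (B1) and (B2) restrict to these parts, since they are unions of fibers of $\pi$. If $(x,\theta)$ is regular and $\theta'\in\partial f(x)$, then $(0,\theta'-\theta)\in P$. So at least $\dim\partial f(x)$ of the numbers $a_i$ vanish.

\emph{Case 1: $\dim\partial f(x)=0$.} Here $\pi$ is one-to-one. So (B1) gives
$$
(w_0+\eta w_1)\sigma_0\geq3w_2\sigma_2+\lambda(1-2|\theta|)_+\sigma_*
$$
almost everywhere, with equality where $f<0$. Since $\sigma_*=0$ in the other cases, the last assertion of the proposition follows. Where $t\leq N\epsilon$ we have $|\theta|>1/2$, and the density of the left side of \eqref{eq:estimate} is at most $4w_2\sigma_2\leq4N\epsilon\sigma_2$. Where $t>N\epsilon$ we have $w_0=0$, $w_1=1$, and $3w_2\sigma_2\leq\sigma_0$. Since $w_2\leq1/2$, \eqref{eq:algebra} gives $(w_2\sigma_2)^2\leq\sigma_0\sigma_2/6\leq\sigma_1^2/4$. So \eqref{eq:estimate} holds on this part.

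\emph{Case 2: $\dim\partial f(x)\geq1$ and $\dim\partial f(x)>n-4$.} Here $\sigma_2=\sigma_*=0$ by \eqref{eq:sigma}. So $\beta=0$, and (B1) gives $\alpha=0$ where $f<0$. Thus the left side of \eqref{eq:estimate} vanishes.

\emph{Case 3: $n=5$ and $\dim\partial f(x)=1$.} Let $E$ be the set of these points $x$, which form the creases of $f$. In a global frame, almost every level set in $\Lambda$ of each component of $\theta$ is countably $4$-rectifiable \cite[3.2.15]{Fe}. Countably many such level sets meet every fiber over $E$. So $E$ is countably $4$-rectifiable. For $x\in E$ write the relative interior of $\partial f(x)$ as $\{\theta_0+se:s\in I\}$, where $|e|=1$ and $\theta_0\perp e$. Then $t=\tau-s^2/2$, with $\tau=t(\theta_0)$. At regular points over $x$ we may take $e_5=\pm e$ and $a_5=0$. The $4$-dimensional Jacobian of $\pi$ is then $\mathcal J:=a_1a_2a_3a_4$, and $\sigma_2=p(x)\mathcal J$, where $p(x)\geq0$ is the Pfaffian of $Q$ on $e^\perp$.

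By the coarea formula \cite[3.2.22]{Fe}, there is a Borel set $E_0\subset E$ with $\H^4(E_0)=0$ such that, for $x\in E\setminus E_0$, almost every $s\in I$ gives a regular point with $\mathcal J>0$. Over $E_0$ we have $\mu_2=0$, and we conclude as in Case 2.

Let $x\in E\setminus E_0$. We claim that $\mathcal J>0$ at \emph{every} regular point over $x$. Otherwise, by Lemma \ref{lem:regular}, there is a plane $\Pi\subset T_xM$ such that $L|y_\Pi|^2$ is a lower form at some point of the fiber for all $L$, where $y_\Pi$ is the projection of $y$ to $\Pi$. Taking convex combinations with the lower form $0$, we see that the same holds at every interior point of the fiber. At regular points this forces $v\perp\Pi$ for all $(v,v')\in P$. So $\mathcal J=0$ for almost every $s$, a contradiction.

It follows from the claim and the coarea formula that, over $E\setminus E_0$,
$$
d\mu_j=(\sigma_j/\mathcal J)\,ds\,d\H^4(x).
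$$
At regular points $\sigma_0/\mathcal J=\det B_s$, where $B_s:=\sum_{i\leq4}(b_i/a_i)y_i^2$ is a form on $e^\perp$. By Lemma \ref{lem:regular}, $B_s$ is the largest restriction to $e^\perp$ of a lower form. So $B_s$ is concave in $s$. By Minkowski's determinant inequality, $(\det B_s)^{1/4}$ therefore agrees almost everywhere with a concave function $u$ on $I$.

Let $A$, $T$, $G$, $\mathsf a$, $\mathsf t$ be as in Lemma \ref{lem:segment}. Over $x$, the measures $\alpha$ and $\beta$ restrict to $\mathsf a$ and $3p\,\mathsf t$. Let $\mathcal B:=pT$ and $\mathcal C$ be the fiber integrals of $w_2\mu_2$ and $w_1\mu_1$ respectively. By (B1) and \eqref{eq:algebra}, for almost every $x$,
\begin{equation}\label{eq:fiber}
A\geq3\mathcal B,\ \text{ with equality if }f(x)<0,\qquad\text{and}\qquad\mathcal C^2\geq\tfrac{12}5\,p\,G^2 .
\end{equation}
So the fiber integral of the left side of \eqref{eq:estimate} is $\mathcal B$ if $f(x)=0$, and is at most $4\mathcal B$ if $f(x)<0$. We may assume that $\mathcal B>0$. If $\sup_It<N\epsilon$, then $4\mathcal B\leq4N\epsilon\int_{I\cap\{t>0\}}p\,ds$, which is accounted for by the last term of \eqref{eq:estimate}. So we may also assume that Lemma \ref{lem:segment} applies.

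If $f(x)=0$, then \eqref{eq:fiber} and the first claim of the lemma give
$$
\mathcal C^2\geq\tfrac{12}{25}A\mathcal B\geq\tfrac{36}{25}\mathcal B^2,
$$
and so $\mathcal B\leq\frac56\mathcal C$. Now suppose that $f(x)<0$. Since $\alpha$ and $\beta$ have the same mass over $x$, the fiber integral of $\theta(\alpha-\beta)$ equals $me$, where $m:=\int s\,d(\mathsf a-3p\,\mathsf t)$. Choose the sign of $e$ so that $m\geq0$. If $m=0$, then (a) holds. Apply (B2) to a countable dense set of points $y$. This shows that, for almost every such $x$, $m\langle e,\log_xy\rangle\geq0$ for all $y\in\dom f$. So if $m>0$, then by \eqref{eq:sub} the set $\partial f(x)$ is unbounded in the direction $-e$, and (b) holds. In either case
$$
\mathcal C^2\geq6A\mathcal B=18\mathcal B^2,
$$
and so $4\mathcal B\leq\frac{19}{20}\mathcal C$. Integrating over $E\setminus E_0$ completes the proof.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:main2}}\label{sec:proofs}

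\begin{proof}[Proof of Theorem \ref{thm:main2}]
Let $\Omega$ be the convex hull of $\Gamma$, which is compact because balls are convex. Let $N$ and $\eta$ be as in Proposition \ref{prop:estimate}, fix $\lambda\geq0$, and let $f=f_{\lambda,\epsilon}$ be given by Proposition \ref{prop:exist}. Set
$$
\omega_\epsilon:=\int_0^1w_0\Big(\frac{1-s^2}2\Big)s^{n-1}\,ds,
$$
and note that $\omega_\epsilon\to1$ as $\epsilon\to0$. The right side of \eqref{eq:CGB} equals $\omega_\epsilon|\S^{n-1}|$. So \eqref{eq:CGB} and \eqref{eq:estimate} yield
\begin{equation}\label{eq:key}
\omega_\epsilon|\S^{n-1}|+\frac1{20}\int w_1\,d\mu_1\leq\int_{\{f=0\}}w_0\,d\mu_0+C\epsilon,
\end{equation}
where, here and below, $C$ does not depend on $\epsilon$ or $\lambda$. If $\min f\leq-\Delta-1$, then the integral on the right vanishes by \eqref{eq:min}. This is impossible for small $\epsilon$. Thus $\dom f=\Omega$.

Let $(x,\theta)$ be a regular point with $f(x)=0$ and $\sigma_0>0$. Lemma \ref{lem:cut}, applied to $X=\Gamma\times\{0\}$, shows that $x\in\Gamma$. Since $f\leq0$ on $\Gamma$, \eqref{eq:sub} shows that $\theta$ is normal to $\Gamma$. So these points lie in the normal bundle of $\Gamma$, which is an immersed $n$-dimensional submanifold of $TM$. At almost all of them $P$ coincides with the tangent space of that submanifold, which consists of the vectors $(v,A_\theta v+v^\perp)$, for $v$ tangent and $v^\perp$ normal to $\Gamma$. Since all $b_i>0$, it follows from Lemma \ref{lem:regular} that $A_\theta>0$. On the normal bundle, $|\Phi_0|$ is $|\det A_\theta|$ times the product of the volume elements of $\Gamma$ and of the normal spaces. Using polar coordinates in the normal spaces, we obtain
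\begin{equation}\label{eq:contact}
\int_{\{f=0\}}w_0\,d\mu_0\leq\omega_\epsilon\,\G_+(\Gamma).
\end{equation}
Letting $\epsilon\to0$ in \eqref{eq:key} and \eqref{eq:contact} gives $\G_+(\Gamma)\geq|\S^{n-1}|$.

Now suppose that equality holds, and take $\lambda>0$. By \eqref{eq:key} and \eqref{eq:contact}, $\int w_1\,d\mu_1\leq C\epsilon$. Then $\int w_2\,d\mu_2\leq C\epsilon$ by \eqref{eq:estimate}, and $\int_{\{f<0\}}w_1\,d\mu_0\leq C(\epsilon+\lambda)$ by (B1). Let $f_\lambda\in\F$ be the limit of $f_{\lambda,\epsilon}$ along a sequence $\epsilon\to0$. Then $\dom f_\lambda=\Omega$. By Propositions \ref{prop:measures}(ii) and \ref{prop:estimate}, the measures of $f_\lambda$ satisfy, on $\{|\theta|<1\}$,
\begin{equation}\label{eq:limit}
\mu_1=\mu_2=0,\qquad\mu_0(\{f_\lambda<0\})\leq C\lambda,\qquad\eta\,\mu_0\geq\lambda(1-2|\theta|)_+\,\mu_* .
\end{equation}

We claim that $\min f_\lambda\to0$ as $\lambda\to0$. Otherwise some sequence $f_\lambda$ converges to $f\in\F$ with $\min f<0$. By \eqref{eq:limit}, the measures $\mu_0$, $\mu_1$, $\mu_2$ of $f$ vanish on $\{|\theta|<1,\ f<0\}$. By \eqref{eq:min}, this set contains $\Lambda_f\cap\{|\theta|\leq\varrho\}$ for some $\varrho>0$. Now apply \eqref{eq:CGB} to weights which vanish for $|\theta|\geq\varrho$, with $w_0\geq0$ and $w_0>0$ near $\theta=0$. The left side is zero and the right side is positive. This contradiction proves the claim.

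Let $U$ be an open ball at distance $d>0$ from the complement of $\Omega$. For $x\in U$, the set $\partial f_\lambda(x)$ is nonempty, and by \eqref{eq:sub} its elements satisfy $|\theta|\leq-\min f_\lambda/d$. So we may fix $\lambda$ such that $|\theta|<1/2$ over $U$. By the area formula, almost every $x\in U$ lies under a regular point with $\sigma_*>0$. By \eqref{eq:limit} we may assume that $\sigma_0>0$ and $\sigma_1=0$ there. Then all $a_i$ and $b_i$ are positive, and \eqref{eq:sigma} gives $K(e_i,e_k)=0$ for all $i<k$. So the scalar curvature of $M$ vanishes on $U$. Since $K\leq0$, $U$ is flat. If $\Omega$ has interior points, then such balls cover a dense subset of $\Omega$, and therefore $\Omega$ is flat.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
At each point of $\Gamma$ at most one unit normal has $A_\nu>0$. So $\tilde\G(\Gamma)\geq\G_+(\Gamma)\geq|\S^{n-1}|$ by Theorem \ref{thm:main2}.

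Suppose that equality holds. Fix $y\in\Gamma$, and let $x$ be a point of $\Gamma$ farthest from $y$. The geodesic from $y$ to $x$ is orthogonal to $\Gamma$ at $x$. So the geodesics from $y$ to points of $\Gamma$ near $x$ cover an open set. Thus the convex hull $\Omega$ of $\Gamma$ has interior points, and is flat by Theorem \ref{thm:main2}. For an interior point $o$ of $\Omega$, it follows that $\log_o$ is an isometry from $\Omega$ onto a convex body in $T_oM$. It carries $\Gamma$ to a closed hypersurface immersed in Euclidean space with total absolute curvature $|\S^{n-1}|$. By the Chern-Lashof theorem \cite{CL}, that hypersurface is embedded and bounds its convex hull. Hence $\Gamma$ is embedded and bounds $\Omega$.
\end{proof}

\begin{note}
For $n\leq4$, Case 3 in the proof of Proposition \ref{prop:estimate} does not occur. So condition (B2) and Lemma \ref{lem:segment} are needed only in dimension five.
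\end{note}

\begin{note}\label{note:higher}
The construction in Section \ref{sec:balanced} does not depend on the dimension, but the estimates in Section \ref{sec:creases} do. In dimension $n$ the measure $\mu_2$ may charge fibers $\partial f(x)$ of dimension up to $d=n-4$. If such a fiber contains the unit ball of $\R^d$, and $u$ is constant on it, then $G^2/(AT)\to(d+2)/d$ as $\epsilon,\eta\to0$. In view of Lemma \ref{lem:Pf}, our argument needs this ratio to be at least $5/3$, which means $n\leq7$. This suggests that Theorem \ref{thm:main} might persist in dimensions six and seven. A proof along these lines would require a version of Lemma \ref{lem:segment} for fibers of dimension two and three, as well as control of the terms of third order in the curvature. We have not established these.
\end{note}

\end{document}
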